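\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem*{Iter}{Iterative Lemma}
\def\TT{\mathbb T}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\e{\varepsilon}\def\l{\lambda}\def\o{\omega}\def\HH{\mathsf H}

\begin{document}

\title{Absolutely Continuous Spectrum at Large Coupling is Locally Generic for Finitely Smooth Quasi-Periodic Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a non-constant analytic potential, and for a cosine-like $C^2$ potential, the Lyapunov exponent of a one-frequency Schr\"odinger operator is positive at all energies once the coupling is large. We prove that in every finite smoothness this fails on a locally generic set. Fix a Diophantine frequency and consider the $C^r$ potentials which take some regular value more than $r$ times. Near a typical one, and at every large coupling, the potentials with absolutely continuous spectrum are dense. They contain an open and dense set if $r$ is large. For a generic nearby potential, the Lyapunov exponent is discontinuous on a set of energies of positive measure. As a consequence, a generic $C^2$ potential has uniformly positive exponent at all large couplings if and only if it has exactly two critical points.
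\end{abstract}

\section{Introduction and Results}

Let $\TT=\RR/\ZZ$ and $V\in C^0(\TT,\RR)$. The quasi-periodic Schr\"odinger operator with frequency $\o$ and phase $x$ acts on $\ell^2(\ZZ)$ by
$$(H_{V,x}\psi)(j)=\psi(j+1)+\psi(j-1)+V(x+j\o)\psi(j).$$
Solutions of $H_{V,x}\psi=E\psi$ are propagated by the Schr\"odinger cocycle $(\o,A)$, where
$$A=S_{E-V},\qquad S_f(x)=\begin{pmatrix}f(x)&-1\\1&0\end{pmatrix}.$$
With $A^n(x)=A(x+(n-1)\o)\cdots A(x)$, its Lyapunov exponent (LE) is
$$L(V,E)=\lim_{n\to\infty}\frac1n\int_\TT\log\|A^n(x)\|\,dx .$$
It is upper semicontinuous in $(V,E)$. Throughout the paper $\o$ is Diophantine: $\|k\o\|\ge\gamma|k|^{-\tau}$ for all $k\ne0$, with some $\gamma>0$ and $\tau>1$.

For analytic potentials the regime of large coupling is well understood. Herman \cite{He} and Sorets and Spencer \cite{SS} proved that $L(\l V,E)$ is of order $\log\l$ for all $E$, if $V$ is non-constant and $\l$ is large. This excludes absolutely continuous spectrum, and Anderson localization holds for almost every frequency \cite{BG}. The LE is continuous \cite{BJ}. At any coupling, a typical analytic potential has only finitely many transitions between the absolutely continuous and the localized regime \cite{Av1,Av2}.

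In the $C^0$ topology, positivity of the LE is stable only at uniformly hyperbolic cocycles \cite{Bo}. Nevertheless a generic continuous potential has no absolutely continuous spectrum \cite{AD}.

The smooth case lies in between. For $C^2$ potentials with exactly two critical points, both non-degenerate, localization at large coupling goes back to Sinai \cite{Sin} and Fr\"ohlich, Spencer and Wittwer \cite{FSW}; see also \cite{FV}. Wang and Zhang \cite{WZ} proved for these potentials that $\inf_EL(\l V,E)>0$ for all large $\l$. More general shapes were treated under Gevrey and transversality assumptions \cite{El2,Kl}, or by excluding frequencies and varying the potential \cite{Ch}. In the opposite direction, Wang and You constructed smooth cocycles at which the LE is discontinuous \cite{WY1}, and then smooth Schr\"odinger cocycles with large LE which are limits of cocycles with zero LE \cite{WY2}. There are now Gevrey examples of discontinuity, in the potential \cite{GWYZ} and in the energy \cite{XZ}.

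These counterexamples are specially designed potentials, which leaves two questions. Are they exceptional, so that large coupling still gives a positive LE at all energies for a generic smooth potential? And, as asked in \cite{WY2}, can a small smooth perturbation of a localized operator change the nature of its spectrum? We show that in finite smoothness the answer to the first question is no, and that the change can be as drastic as possible.

Call an open interval an \emph{a.c.\ window} of $V$ if $H_{V,x}$ has absolutely continuous spectrum in it for every $x$, and no singular spectrum in it for almost every $x$. For an integer $r\ge1$ let
$$\mathcal V_r=\{V\in C^r(\TT,\RR):\ \text{some regular value of $V$ has more than $r$ preimages}\}.$$
This is a non-empty open set. The word generic is used in the sense of Baire.

\begin{Theorem}\label{T1}
There is $r_0=r_0(\o)$ such that the following holds for every integer $r\ge1$. Each $V$ in an open and dense subset of $\mathcal V_r$ has a neighborhood $\mathcal U\subset C^r(\TT,\RR)$ and a number $\l_0$ such that, for every $\l\ge\l_0$:
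\begin{enumerate}
\item The set of $W\in\mathcal U$ for which $\l W$ has an a.c.\ window is dense in $\mathcal U$. If $r\ge r_0$, it contains an open and dense subset of $\mathcal U$.
\item For generic $W\in\mathcal U$ there is a set of energies $E$ of positive Lebesgue measure at which
$$L(\l W,E)\ge\tfrac12\log\l\qquad\text{and}\qquad\liminf_{E'\to E}L(\l W,E')=0 .$$
If $r\ge r_0$, every neighborhood of each of these energies contains an a.c.\ window of $\l W$.
\end{enumerate}
\end{Theorem}

Thus for $r\ge r_0$, positivity of the LE at all energies and Anderson localization are both \emph{nowhere dense} in $\mathcal U$, however large the coupling is. One can also fix the potential and let the coupling vary.

\begin{Corollary}\label{C1}
For generic $V\in\mathcal V_r$ there is $\l_0$ such that $\inf_EL(\l V,E)=0$ for generic $\l\ge\l_0$. If $r\ge r_0$, then $\l V$ has an a.c.\ window for an open and dense set of $\l\ge\l_0$.

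In particular, for generic $V$ in $C^2(\TT,\RR)$ or in $C^3(\TT,\RR)$, we have $\inf_EL(\l V,E)>0$ for all large $\l$ if and only if $V$ has exactly two critical points.
\end{Corollary}

The instability is present at the almost Mathieu operator itself. The potential $\l\cos2\pi\kappa x$ gives that operator with frequency $\kappa\o$. For $\l>2$ it has positive LE at all energies \cite{He} and Anderson localization for almost every phase \cite{Ji}.

\begin{Corollary}\label{C2}
For every integer $\kappa\ge1$ and every large $\l$, the potential $\l\cos2\pi\kappa x$ is a $C^{2\kappa-1}$ limit of trigonometric polynomials which have an a.c.\ window.
\end{Corollary}

All of this follows from Theorem \ref{T2} below. We call a cocycle $(\o,A)$ \emph{parabolic} if there are $c\in\RR$ and $Z\in C^\infty(\RR,SL(2,\RR))$, with $Z(x+1)=\pm Z(x)$, such that
$$Z(x+\o)^{-1}A(x)Z(x)=\pm\begin{pmatrix}1&c\\0&1\end{pmatrix}.$$
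A parabolic cocycle has zero LE.

\begin{Theorem}\label{T2}
Let $V\in C^1(\TT,\RR)$ have a regular value $e$ with $d\ge2$ preimages, at which the values of $V'$ are pairwise distinct. There are a $C^1$ neighborhood $\mathcal U$ of $V$ and a number $\l_0$ with the following property. For all $W\in\mathcal U$ and $\l\ge\l_0$ there is a set $X(\l,W)\subset\RR$ of positive measure such that, for $E\in X(\l,W)$:
\begin{enumerate}
\item $L(\l W,\l E)\ge\frac12\log\l$.
\item If $W\in C^r$ with $1\le r<d$, there are $W_n\in C^\infty$ such that $W_n\to W$ in $C^r$ and $(\o,S_{\l(E-W_n)})$ is parabolic.
\end{enumerate}
The same conclusions hold for $W=\cos2\pi\kappa x$, $d=2\kappa$ and all large $\l$.
\end{Theorem}

\begin{Remark}
By \cite{WZ}, the words ``more than $r$'' in the definition of $\mathcal V_r$ cannot be replaced by ``at least $r$'' when $r=2$. We do not study the optimality of this threshold for larger $r$. We make no claim about the $C^\infty$ topology, or about potentials which are typical in the sense of measure, as in \cite{Ch}.
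\end{Remark}

\begin{Remark}
The open and dense set in Theorem \ref{T1} contains analytic potentials. This is consistent with \cite{SS}, where the threshold for the coupling depends on an analytic norm. Theorem \ref{T1} shows that no $C^r$ norm can take its place. Part 2 shows that the finiteness of the number of transitions in \cite{Av1} fails, locally generically, in $C^r$.
\end{Remark}

The proof of Theorem \ref{T2} has three parts. For most energies near $e$ the cocycle has exactly $d$ critical points, at which the expanded and contracted directions cross, and all $d$ crossings are transversal (Section 2). This part is a multi-scale argument of a known kind \cite{FSW,Yo,Bj1}. We then place the $d$ critical points on a single orbit, at very different distances from one another. The interaction along this orbit can be tuned so that they merge into one tangency of order $d$ (Section 3). Such a tangency can be flattened by a $C^{d-1}$ small perturbation. On the flat part we may pass from the unstable to the stable direction at almost no cost. This gives a family of smooth invariant sections whose exponent runs from positive to negative values, and the one with exponent zero reduces the cocycle (Section 4).

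The use of flat critical points to destroy the LE is due to Wang and You \cite{WY1,WY2}, and the exchange of the two directions goes back to Ma\~n\'e and Bochi \cite{Bo}. Building a tangency of high order from simpler ones is inspired by the work of Gonchenko, Turaev and Shilnikov \cite{GTS} on Newhouse domains. What is new here is that no degeneracy is put in by hand, so the construction works on an open set, and that it ends with reducibility.

\medskip
\noindent{\it More results on zero LE and degenerate energies.} Bjerkl\"ov \cite{Bj2} gave explicit analytic potentials of arbitrarily large size with zero LE, and Bjerkl\"ov and Krikorian \cite{BK} gave examples with mixed spectrum. The failure of almost reducibility in the smooth category, due to Avila and Krikorian, is discussed in \cite{FK}. Ye and You \cite{YY} tuned the coefficients of a trigonometric polynomial of degree $\kappa$ to get a spectral edge at which the integrated density of states has H\"older exponent exactly $1/(2\kappa)$. Analytic perturbations of $\l\cos2\pi\kappa x$ are studied in \cite{LWX}.

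\section{The construction of the critical intervals}

Put $\e=1/\l\le1$ and $v=W-E$. We work with the operator $\l^{-1}(H_{\l W,x}-\l E)$, that is,
$$(\HH(x)\psi)(j)=\e\psi(j+1)+\e\psi(j-1)+v(x+j\o)\psi(j).$$
The corresponding cocycle is $(\o,S_{-\l v})$. For $n\ge2$, the \emph{box} $(x,n)$ is the restriction of $\HH(x)$ to the sites $0<j<n$. Its \emph{endpoints} are $x$ and $x+n\o$, and we say that the site $j$ lies in a set $I$ if $x+j\o\in I$. When the box is invertible, we write $G_n(x)$ for its inverse and set
$$m_n^+(x)=\e^2G_n(x)(1,1),\qquad m_n^-(x+n\o)=\e^2G_n(x)(n-1,n-1),$$
$$t_n(x)=-\e^2G_n(x)(1,n-1).$$
The elementary properties of these functions are collected in Appendix A.

An \emph{excursion} from an open set $I\subset\TT$ is a box whose endpoints lie in $\bar I$ and none of whose sites lies in $I$. By the Diophantine condition, an orbit segment of length $C\rho^{-\tau}$ meets every interval of length $\rho$. This bounds the length of excursions.

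Fix an even number $d\ge2$, non-zero numbers $w_1,\dots,w_d$ of alternating signs, and constants $K>1$, $\sigma\ge1$ and $0<\theta\le\frac1{10}\min\{1,|w_1|,\dots,|w_d|\}$. In this section all radii $\rho$ are below a threshold which depends only on $\o,d,w_i,K,\theta$. In particular the threshold does not depend on $\e$ or $\sigma$. Write
$$l=\log(1/\rho),\qquad\Theta(\rho)=e^{-l^2/100}.$$
A box $(x,n)$ is \emph{$\rho$-good} if $\|G_n(x)\|<\rho^{-2}$ and $|t_n(x)|<e^{-(\sigma+10/l)n}$.

\begin{Definition}
A potential $v$ with $\|v\|_{C^1}<K-1/l$ is \emph{$\rho$-regular} if there are centers $c_1,\dots,c_d\in\TT$ and integers $n_i^\pm\ge l^2/25$ with the following properties, where $I_i=(c_i-\rho,c_i+\rho)$ and $I=\bigcup I_i$.
\begin{itemize}
\item[\rm(R1)] $\|c_i-c_j-k\o\|>2\rho$ for $|k|\le l^2$, unless $i=j$ and $k=0$.
\item[\rm(R2)] Every excursion from $I$ is $\rho$-good.
\item[\rm(R3)] For $x\in\bar I_i$, the \emph{reference boxes} $(x,n_i^+)$ and $(x-n_i^-\o,n_i^-)$ are $\rho$-good and have no site in $\bar I$.
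\item[\rm(R4)] Let $g_i(x,s)$ be the function $v-m^-_{n_i^-}-m^+_{n_i^+}$, computed with $v-s$ in place of $v$. For $x\in\bar I_i$ and $|s|\le\rho^3$,
$$|\partial_xg_i-w_i|<\theta-1/l,\qquad|\partial_sg_i+1|<\theta-1/l,\qquad|g_i(c_i,0)|<\rho^2.$$
\end{itemize}
It is \emph{strongly} $\rho$-regular if {\rm(R1)} holds with $l^3$ in place of $l^2$. We write $g_i(x)=g_i(x,0)$.
\end{Definition}

The inequalities are strict and the excursions form a compact family. Hence $\rho$-regularity is an open condition on $v\in C^1$.

\begin{Proposition}\label{P2}
Let $V$ and $e$ be as in Theorem \ref{T2}, and let $w_i$ be the values of $V'$ on $V^{-1}(e)$, in cyclic order. There are $K,\theta,\rho_0,\l_0$ and a $C^1$ neighborhood $\mathcal U$ of $V$ such that the following holds for $\l\ge\l_0$, $\sigma=\frac12\log\l$ and $\rho_q=\rho_0^{5^q}$.
\begin{enumerate}
\item For $W\in\mathcal U$, the set $X(\l,W)$ of those $E$ for which $W-E$ is strongly $\rho_q$-regular for all $q\ge0$ has positive measure.
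\item If $v\in C^\infty$ is $\rho_q$-regular, there is $K_1$ with the following property. For every large $p$ there is a constant $s$, $|s|\le\rho_q^3$, such that $v-s$ is strongly $\rho_p$-regular, with $\|g_i\|_{C^{d+1}(I_i)}\le K_1$ and $|g_i(c_i)|\le\rho_p^{d+3}$.
\end{enumerate}
\end{Proposition}

The next lemma is used both here and in Section 3.

\begin{Iter}
Let $v$ be $\rho$-regular and $\tilde\rho=\rho^5$. Let $|s|\le\rho^3/2$, and let $u$ be supported in $\bar I$ with $\|u\|_{C^1}\le\rho$. Suppose that the points $\tilde c_i$ satisfy {\rm(R1)} at radius $\tilde\rho$, and that
$$|\tilde c_i-c_i|\le\rho/2,\qquad g_i(\tilde c_i,s)+u(\tilde c_i)=0 .$$
Then $\tilde v=v-s+u$ is $\tilde\rho$-regular with centers $\tilde c_i$. The lengths $\tilde n_i^\pm$ are the first forward and backward return times of $\tilde c_i$ to $\bar I$. If $v,u\in C^k$, then for $|s'|\le\tilde\rho^3$,
\begin{equation}\label{incr}
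\|\tilde g_i(\cdot,s')-g_i(\cdot,s+s')-u\|_{C^k(\tilde I_i)}\le C\,\Theta(\rho),
\end{equation}
where $C$ depends only on $k$, $\|v\|_{C^k}$ and $\|\tilde v\|_{C^k}$.
\end{Iter}

\begin{proof}
The boxes in (R2) and (R3) have no site in $I$, so they are not affected by $u$. Subtract from the potential a constant of size at most $\rho^3$, and move the phase by at most $\tilde\rho$. By Lemma \ref{A2}(1), these boxes still satisfy
\begin{equation}\label{still}
\|G_n\|\le2\rho^{-2},\qquad|t_n|\le e^{-(\sigma+9/l)n}.
\end{equation}

Take an excursion $(x,n)$ from $\tilde I$ and cut it at its sites in $I$. The pieces are excursions from $I$, and by (R1) they are longer than $l^2$. Let $T$ be the Jacobi matrix of Lemma \ref{A1}. Its off-diagonal entries are at most $e^{-l^2}$ in modulus. By (R3), the two pieces adjacent to a site in $I_i$ contain the reference boxes. So by Lemma \ref{A2}(3), the diagonal entry at that site is $g_i(\cdot,s)+u+O(\Theta(\rho))$. The site lies outside $\tilde I_i$, where $|g_i(\cdot,s)+u|\ge|w_i|\tilde\rho/2$. Hence $\|T^{-1}\|\le C/\tilde\rho$, and Lemma \ref{A1} gives
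$$\|G_n\|\le C\rho^{-9}<\tilde\rho^{-2},\qquad|t_n|\le e^{-(\sigma+9/l)n}(C/\tilde\rho)^{n/l^2}\le e^{-(\sigma+3/l)n}.$$
Since $\log(1/\tilde\rho)=5l$, this proves (R2).

The new reference boxes have length greater than $l^2=(5l)^2/25$, and they are $\tilde\rho$-good by (\ref{still}). At the phase $\tilde c_i$ their sites lie outside $I$, so for phases in the closure of $\tilde I_i$ their sites lie outside the closure of $\tilde I$. This is (R3).

The new reference boxes contain the old ones, whose lengths are at least $l^2/25$. By Lemma \ref{A2}(3), the left side of (\ref{incr}) is at most $Ce^{-l^2/50}\rho^{-2k-2}\le C\Theta(\rho)$. The same bound holds for the derivative in $s'$. Therefore the derivative bounds in (R4) deteriorate by at most $\rho+C\Theta(\rho)<1/l-1/(5l)$, and so does the bound on $\|v\|_{C^1}$. Finally $|\tilde g_i(\tilde c_i)|\le C\Theta(\rho)<\tilde\rho^2$.
\end{proof}

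\begin{Lemma}\label{excl}
Suppose that the $w_i$ are distinct and that $\theta$ is small in terms of them. If $v$ is $\rho$-regular, then $v-s$ is strongly $\rho^5$-regular, by the Iterative Lemma with $u=0$, for all $|s|\le\rho^3/2$ outside a set of measure at most $\rho^4$.
\end{Lemma}

\begin{proof}
By (R4), $g_i(\cdot,s)$ has a unique zero $\tilde c_i(s)$ in $I_i$, and it lies within $C\rho^2$ of $c_i$. Its derivative in $s$ is $1/w_i+O(\theta)$. So for $i\ne j$ the difference $\tilde c_i-\tilde c_j$ has derivative bounded away from zero. For each $k$, the inequality $\|\tilde c_i-\tilde c_j-k\o\|\le2\rho^5$ then holds on a set of $s$ of measure at most $C\rho^5$. We need to exclude it for $O(l^3)$ values of $k$. For $i=j$ it is excluded by the Diophantine condition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Take $\theta$ as in Lemma \ref{excl} and $K=2\|V\|_{C^1}+10$. Choose an interval $\mathcal E$ around $e$, a neighborhood $\mathcal U$ and a constant $c>0$ such that, for $W\in\mathcal U$ and $E\in\mathcal E$:
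\begin{itemize}
\item $W-E$ has exactly $d$ zeros $c_i(E)$;
\item $|W'-w_i|<\theta/2$ within distance $c$ of $c_i(E)$;
\item $|W(x)-E|\ge c\min_i\|x-c_i(E)\|$ for all $x$.
\end{itemize}
As in Lemma \ref{excl}, the strong form of (R1) at radius $\rho_0$ holds for all $E\in\mathcal E$ outside a set of measure $\rho_0^{1/2}$. Fix such an $E$, and let $\l$ be large in terms of $\rho_0$. Any box with no site in $I$ has
$$\|G_n\|\le\frac{2}{c\rho_0},\qquad|t_n|\le\Big(\frac{2\e}{c\rho_0}\Big)^n,$$
so it is $\rho_0$-good. Take $n_i^\pm=\lceil l^2/25\rceil$. The functions $m^\pm_{n_i^\pm}$ and their first derivatives are $O(\e^2\rho_0^{-4})$. Hence $W-E$ is strongly $\rho_0$-regular.

Let $X_q$ be the set of $E\in\mathcal E$ for which $W-E$ is strongly $\rho_q$-regular. Divide $\mathcal E$ into at most $C\rho_q^{-3}$ intervals of length at most $\rho_q^3/2$. By Lemma \ref{excl}, each one which meets $X_q$ is contained in $X_{q+1}$ up to measure $\rho_q^4$. So $|X_q\setminus X_{q+1}|\le C\rho_q$. This proves part 1 if $\rho_0$ is small.

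For part 2, apply Lemma \ref{excl} repeatedly, starting from $v$. The shifts add up to at most $\rho_q^3$. By (\ref{incr}) with $k=d+1$, the functions $g_i$ stay bounded in $C^{d+1}$, and $|g_i(c_i)|\le C\Theta(\rho_{p-1})$ at radius $\rho_p$.
\end{proof}

\begin{Remark}\label{cos}
Let $W=\cos2\pi\kappa x$ and $e=0$. Here the $w_i$ take only two values. Use only centers and reference boxes which are invariant under $x\mapsto x+1/\kappa$. The initial step and the Iterative Lemma with $u=0$ preserve this symmetry. Two centers with equal $w_i$ then differ by some $j/\kappa$, and $\|j/\kappa-k\o\|\ge\kappa^{-1}\|\kappa k\o\|$. So {\rm(R1)} is automatic for such pairs. Thus Proposition \ref{P2} holds for this $W$, with part 2 applied to $v=W-E$.
\end{Remark}

\section{The construction of a flat critical point}

In this section and the next, $\l$ and $K_1$ are fixed and $\rho\to0$. Constants may depend on $\l$ and $K_1$, but not on $\rho$. We write $O(\delta^\infty)$ for a quantity which is $O(\delta^A)$ for every $A$. Fix a smooth function $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$.

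\begin{Proposition}\label{P3}
Let $v\in C^\infty$ be strongly $\rho$-regular, with
$$\|v\|_{C^{d+1}}\le K_1,\qquad\|g_i\|_{C^{d+1}(I_i)}\le K_1,\qquad|g_i(c_i)|\le\rho^{d+3}.$$
If $\rho$ is small, there are $v_1\in C^\infty$ with $\|v_1-v\|_{C^{d+1}}\le\rho$, an interval $J=(x_*-\delta,x_*+\delta)$ with $\delta<\rho$, and a smooth function $g$ on $\bar J$, such that the following holds for the potential $v_1$.
\begin{enumerate}
\item Every excursion from $J$ has $\|G_n\|\le\delta^{-d-1}$ and $|t_n|=O(\delta^\infty)$.
\item If $(x,n^+)$ and $(x-n^-\o,n^-)$ are excursions from $J$, then $v_1-m^-_{n^-}-m^+_{n^+}-g$ and its derivatives of order at most $d$ are $O(\delta^\infty)$ at $x$.
\item $g$ does not change sign, $|g(x)|\ge c|x-x_*|^d$, and $|g^{(k)}|\le\delta^{d-k-o(1)}$ for $0\le k\le d$.
\end{enumerate}
\end{Proposition}

The tangency comes from the following lemma, whose proof is given in Appendix B.

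\begin{Lemma}\label{alg}
Let $N_1$ be large and $N_{j+1}=N_j^2$. Let $a_1,\dots,a_d$ and $b_1,\dots,b_{d-1}$ be smooth real functions near $0$ such that, for $1\le k\le d$,
$$|a_j(0)|\le e^{-cN_1},\qquad|a_j^{(k)}(0)|\le C,\qquad|a_j'(0)|\ge c,\qquad a_j'(0)a_{j+1}'(0)<0,$$
$$e^{-CN_j}\le|b_j(0)|\le e^{-N_j},\qquad|(\log|b_j|)^{(k)}(0)|\le e^{C\sqrt{N_1}}.$$
Then there are polynomials $P_j$ of degree at most $d$, with coefficients at most $e^{-c'N_1}$ in modulus, with the following property. The leading principal minors $D_j(y)$ of the Jacobi matrix with diagonal $a_j+P_j$ and off-diagonal $b_j$ satisfy
$$D_d(y)=O(y^d)\ \text{ as }y\to0,\qquad|D_{d-1}(0)|\ge e^{-C'N_{d-1}}.$$
Here $c',C'>0$ depend only on $c,C,d$.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{P3}]
\emph{Step 1. Placing the critical points on one orbit.} Let $N_1=\lceil\rho^{-(d+3)\tau-1}\rceil$ and $N_{j+1}=N_j^2$. Put $x_1=c_1$, and choose successively integers $n_j\in[N_j,2N_j]$ such that
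$$x_{j+1}:=x_j+n_j\o\quad\text{satisfies}\quad|x_{j+1}-c_{j+1}|\le\rho^{d+3}\qquad(1\le j<d).$$
Let $N=n_1+\dots+n_{d-1}$, so that $N\le\rho^{-C}$. In this proof $\rho_q=\rho^{5^q}$, and $q_*$ is the largest $q$ with $\log^2\rho_q<N_1$. The radius $\rho_*=\rho_{q_*}$ satisfies
\begin{equation}\label{rstar}
e^{-\sqrt{N_1}}\le\rho_*\le e^{-\sqrt{N_1}/5}.
\end{equation}

We claim that the points $x_j$ satisfy (R1) at radius $\rho_q$ for $1\le q\le q_*$. Suppose that $\|x_i-x_j-k\o\|\le2\rho_q$, with $|k|\le\log^2\rho_q<N_1$ and $(i,k)\ne(j,0)$. Then $x_i-x_j-k\o=k'\o$ with $0<|k'|\le2N$. The Diophantine condition gives $\rho_q\ge\rho^C$, so $|k|\le C^2\log^2\rho\le\log^3(1/\rho)$. Since also $\|c_i-c_j-k\o\|\le2\rho$, this contradicts the strong regularity of $v$.

Now apply the Iterative Lemma $q_*$ times, always with $s=0$ and with the $x_j$ as new centers. At radius $\rho_q$, where the current centers and functions are $c_j$ and $g_j$, take
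$$u(x)=-\sum_jg_j(x_j)\,\chi\big((x-c_j)/\rho_q\big).$$
For $q=0$ we have $|g_j(x_j)|\le C\rho^{d+3}$. For $q\ge1$, (\ref{incr}) gives $|g_j(x_j)|\le C\Theta(\rho_{q-1})$. In both cases $\|u\|_{C^{d+1}}\le C\rho_q^2$. We obtain a smooth $\rho_*$-regular potential $v_*$ with centers $x_j$, such that
$$\|v_*-v\|_{C^{d+1}}\le C\rho^2,\qquad\|g_j\|_{C^{d+1}(I_j)}\le K_1+1,\qquad|g_j(x_j)|\le e^{-cN_1}.$$
From now on $I_j$, $n_j^\pm$ and $g_j$ refer to this potential.

\medskip
\emph{Step 2. The chain.} The intervals $I_j$ satisfy $I_{j+1}=I_j+n_j\o$, and so do the intervals of radius $\rho_*^{1/5}$ from the previous stage. Let $Q=\exp(N_1^{1/3})$, so that $Q>N$. By (\ref{rstar}), successive visits of an orbit to the closure of any one of these intervals are at least $2Q$ steps apart. Hence, at both radii, the visits come in \emph{groups}. A group visits the $d$ intervals in order, with gaps $n_1,\dots,n_{d-1}$, at the phases $x_1+y,\dots,x_d+y$. Different groups are at least $Q$ steps apart. In particular,
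$$n_j^+=n_{j+1}^-=n_j\quad(1\le j<d),\qquad n_1^-\ge Q,\qquad n_d^+\ge Q.$$

For $|y|\le\rho_*$ put
$$a_j(y)=g_j(x_j+y),\qquad b_j(y)=t_{n_j}(x_j+y).$$
By Step 1, (R4), (\ref{rstar}) and Lemma \ref{A2}(2), these functions satisfy the hypotheses of Lemma \ref{alg}. Moreover $\|b_j\|_{C^{d+1}}\le e^{-N_1/2}$ on $[-\rho_*,\rho_*]$.

\medskip
\emph{Step 3. The tangency.} Let $P_j$ be given by Lemma \ref{alg}. Define $v_1$ by adding $\chi(y/\rho_*)P_j(y)$ to $v_*$ at $x_j+y\in I_j$. By (\ref{rstar}), this changes the potential by at most $e^{-cN_1}$ in $C^{d+1}$. Excursions from $I$ and reference boxes are not affected. Let $T(y)$ be the Jacobi matrix with diagonal $a_j+\chi(\cdot/\rho_*)P_j$ and off-diagonal $b_j$, and let $D_j(y)$ be its leading principal minors.

On $[-\rho_*,\rho_*]$ we have $D_d=\prod a_j+O(e^{-cN_1})$ in $C^{d+1}$, and $|a_j|\le C\rho_*$. By the Leibniz rule, $D_d^{(d)}=d!\prod a_j'+o(1)$. This is bounded, bounded away from zero, and of constant sign. Since $D_d$ vanishes to order $d$ at $0$ and $d$ is even, $D_d$ does not change sign, and
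\begin{equation}\label{Dd}
|D_d(y)|\ge c|y|^d,\qquad|D_d^{(k)}(y)|\le C|y|^{d-k}\quad(0\le k\le d,\ |y|\le\rho_*).
\end{equation}
Set $\delta=e^{-N^2}$ and $x_*=x_d$. For $|y|\le\delta$ we have $|D_{d-1}(y)|\ge e^{-CN}=\delta^{o(1)}$. Define
$$g(x_*+y)=D_d(y)/D_{d-1}(y).$$
Part 3 follows from (\ref{Dd}).

\medskip
\emph{Step 4. Excursions from $J$.} Note that $e^{-Q}=O(\delta^\infty)$, because $N\le N_1^C$. Take an excursion from $J$ and cut it at its sites in $I$. These sites form some complete groups, each with $|y|\ge\delta$, followed by the first $d-1$ members of a group with $|y|\le\delta$.

By Lemma \ref{A2}(3), the Jacobi matrix $T$ of Lemma \ref{A1} is block diagonal up to an error of norm $C\rho_*^{-2}e^{-Q}$. Its blocks are the matrices $T(y)$ for the complete groups, and the leading $(d-1)\times(d-1)$ block of $T(y)$ for the last one. These blocks have bounded entries, and determinants at least $c\delta^d$ in modulus. So $\|T^{-1}\|\le C\delta^{-d}$, and $\|G_n\|\le C\rho_*^{-4}\delta^{-d}\le\delta^{-d-1}$. Each group is preceded by a piece of length at least $Q$. Hence in the product formula of Lemma \ref{A1}, each group contributes a factor at most $e^{-Q}(C\delta^{-d})^d$. This proves part 1.

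Finally let $x=x_*+y\in\bar J$. Consider the box of length $N+n_1^-$ which ends at $x$, and the reference box $(x,n_d^+)$. Neither has a site in $\bar J$. Both satisfy the bounds of part 1; for the first one, apply Lemma \ref{A1} to its $d-1$ sites in $I$. The function
$$v_1-m^-_{N+n_1^-}-m^+_{n_d^+}$$
is the Schur complement, onto the site $x$, of the box formed by these two boxes and that site. Eliminating first the sites outside $I$ leaves the matrix $T(y)$. So this function equals $D_d/D_{d-1}=g$. The excursions in part 2 contain the two boxes, and their lengths are at most $C\delta^{-\tau}$. Part 2 now follows from Lemma \ref{A2}(3).
\end{proof}

\section{The construction of the parabolic cocycle}

\begin{Proposition}\label{P4}
Let $v_1$ and $\delta$ be as in Proposition \ref{P3}. If $\rho$ is small, there is $v_3\in C^\infty$ such that $\|v_3-v_1\|_{C^{d-1}}\le\delta^{1/2}$ and $(\o,S_{-\l v_3})$ is parabolic.
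\end{Proposition}

\begin{proof}
Changing the sign of the potential changes the sign of $g$, and preserves the other hypotheses and the conclusion. So we assume that $g\ge0$. Let $\eta=\delta^B$, where $B>d$ will be chosen in Step 4 in terms of $d$ and $\tau$ only. Let $J'=[x_*-\delta/2,x_*+\delta/2]$.

\medskip
\emph{Step 1. Flattening.} With $\chi_1(x)=\chi((x-x_*)/\delta)$, define $\hat g$ on $J$ by
$$\log\hat g=(1-\chi_1)\log g+\chi_1\log\eta .$$
Then $\hat g=\eta$ on $J'$, and $\hat g=g$ near the ends of $J$. Outside $J'$ we have $g\ge c\delta^d$. So Proposition \ref{P3}(3) gives
\begin{equation}\label{ghat}
\eta\le\hat g\le\delta^{d-o(1)},\qquad|(\log\hat g)^{(k)}|\le\delta^{-k-o(1)}\quad(1\le k\le d).
\end{equation}
Hence $|\hat g^{(k)}|\le\delta^{d-k-o(1)}$. Let $v_2=v_1+\hat g-g$ on $J$, and $v_2=v_1$ elsewhere. Then $v_2$ is smooth and $\|v_2-v_1\|_{C^{d-1}}\le\delta^{1-o(1)}$. Excursions from $J$ are not affected. In Steps 2--4, all boxes and solutions refer to $v_2$.

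\medskip
\emph{Step 2. Hyperbolicity.} Cut the whole line at its sites in $J$. The Jacobi matrix of Lemma \ref{A1} has diagonal $\hat g+O(\delta^\infty)\ge\eta/2$ and off-diagonal $O(\delta^\infty)$. So $\HH(x)$ is invertible for every $x$. By Johnson's theorem \cite{Jo}, the cocycle $A=S_{-\l v_2}$ is uniformly hyperbolic. Its invariant directions are smooth, because $A$ is smooth and the base is a rotation.

For $x\in J$ the same argument applies to the half-lines $j\ge1$ and $j\le-1$. The inverses have norm at most $\delta^{-B-2d-3}$. Let $m^\pm_\infty(x)$ be the corresponding functions. By Lemma \ref{A2}(3) and Proposition \ref{P3}(2),
\begin{equation}\label{close}
v_2-m^-_{n^-}-m^+_{n^+}=\hat g+O(\delta^\infty)\quad\text{at $x$, with derivatives up to order $d-1$},
\end{equation}
whenever each of $n^\pm$ is either $\infty$ or the length of an excursion adjacent to $x$. Put
$$\Gamma=v_2-m^-_\infty-m^+_\infty>0\quad\text{on }J.$$
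For $x\in J$, let $\psi_x^\pm$ be the solution of $\HH(x)\psi=0$ which decays at $\pm\infty$ and has $\psi_x^\pm(0)=1$. Then $\e\psi_x^\pm(\pm1)=-m^\pm_\infty(x)$. The equation at the site $0$ gives
\begin{equation}\label{wr}
\e\big(\psi_x^+(1)-\psi_x^-(1)\big)=\Gamma(x).
\end{equation}

Choose smooth non-vanishing vector fields $U,S$ on $\RR$ spanning the unstable and stable directions. Their determinant has constant sign. So we may take $(U,S)(x+1)=\pm(U,S)(x)$, with a common sign. Their first components do not vanish over $J$. After changing the sign of $S$ and rescaling by positive periodic functions, we may assume that
$$U(x)=\pm\big(1,\psi_x^-(-1)\big),\qquad S(x)=\pm\big(1,\psi_x^+(-1)\big)\qquad\text{over }J',$$
again with a common sign. Write
$$A(x)U(x)=\mu_u(x)U(x+\o),\qquad A(x)S(x)=\mu_s(x)S(x+\o).$$
The functions $\mu_u,\mu_s$ are smooth, periodic and of the same sign, and
$$\int\log|\mu_u|=-\int\log|\mu_s|>0 .$$
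Let $\phi=\log(\mu_u/\mu_s)$ and $\phi_j(x)=\sum_{0\le i<j}\phi(x+i\o)$. Then $A(x)$ maps the line of $U+e^FS$ at $x$ to the line of $U+e^{F-\phi(x)}S$ at $x+\o$.

\medskip
\emph{Step 3. A family of invariant sections.} Let $\chi_0(x)=\chi(2(x-x_*)/\delta)$, which is supported in the interior of $J'$. For $j\ge0$ put
$$\pi_j(x)=\chi_0(x+j\o)\prod_{0\le i<j}\big(1-\chi_0(x+i\o)\big).$$
Every orbit meets $\{\chi_0=1\}$ within $C\delta^{-\tau}$ steps. So $\pi_j=0$ for $j>C\delta^{-\tau}$, and $\sum_j\pi_j=1$. Define smooth functions on $\TT$ by
$$F^-=\sum_{j\ge0}\pi_j\phi_j,\qquad F^+(x)=F^-(x+\o)+\phi(x)=\sum_{j\ge1}\pi_{j-1}(x+\o)\phi_j(x).$$
Then $F^-=(1-\chi_0)F^+$. In particular $F^-=F^+$ outside the support of $\chi_0$.

Let $p(F)=e^F/(1+e^F)$. For $z\in\RR$ define
$$u_z=-\Gamma\cdot\big(p(F^++z)-p(F^-+z)\big),\qquad\xi_z=U+e^{F^-+z}S,$$
where $u_z=0$ outside $J'$. The function $u_z$ is smooth. We claim that $A_z=S_{-\l(v_2+u_z)}$ satisfies
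\begin{equation}\label{inv}
A_z(x)\xi_z(x)=\mu_z(x)\xi_z(x+\o),\qquad\mu_z=\mu_u\,\frac{1+e^{F^-+z}}{1+e^{F^++z}}.
\end{equation}

Outside the support of $\chi_0$ this is clear. For $x\in J'$ write $p^\pm=p(F^\pm(x)+z)$, and consider the two solutions
$$\varphi^\pm=(1-p^\pm)\psi_x^-+p^\pm\psi_x^+ .$$
Both equal $1$ at the site $0$. By (\ref{wr}), $\e\varphi^+(1)=\e\varphi^-(1)-u_z(x)$. This says that
$$A_z(x)\big(1,\varphi^-(-1)\big)=A(x)\big(1,\varphi^+(-1)\big).$$
Up to a sign independent of the superscript, $(1,\varphi^\pm(-1))=(U+e^{F^\pm+z}S)/(1+e^{F^\pm+z})$. Since $F^+(x)-\phi(x)=F^-(x+\o)$, we get (\ref{inv}).

\medskip
\emph{Step 4. The size of $u_z$.} Let $x$ and $x+j\o$ lie in $J'$, with $1\le j\le C\delta^{-\tau}$. Then $\phi_j(x)=\log(\psi_x^-(j)/\psi_x^+(j))$. Constancy of the Wronskian and (\ref{wr}) give $\psi_x^+(j)\psi_x^-(j)\Gamma(x+j\o)=\Gamma(x)$. Hence
\begin{equation}\label{phij}
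\phi_j(x)=\log\Gamma(x)-\log\Gamma(x+j\o)-2\log|\psi_x^+(j)|.
\end{equation}
Suppose that $(x',n)$ is an excursion with both endpoints in $J$. Express $\psi^+_{x'}(n-1)$ through $G_n(x')$ and the values at the endpoints, and use the equation at the site $n$. This gives
$$\psi^+_{x'}(n)=-\frac{t_n(x')}{(v_2-m_n^--m^+_\infty)(x'+n\o)} .$$
The identity persists for nearby $x'$ with the same $n$. The number $\psi_x^+(j)$ is a product of at most $j$ such factors, one for each pair of successive visits to $J$.

By (\ref{ghat}) and (\ref{close}), the logarithm of each denominator, and also $\log\Gamma$, has $k$-th derivative at most $\delta^{-k-1}$ in modulus for $0\le k\le d-1$. By Proposition \ref{P3}(1) and Lemma \ref{A2}(2), the $k$-th derivative of $\log|t_n|$ is at most $C\delta^{-\tau-(d+1)k}$. Also $|\pi_j^{(k)}|\le C\delta^{-(\tau+1)k}$. Inserting these bounds in (\ref{phij}), we find
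$$\|F^\pm\|_{C^{d-1}(J')}\le\delta^{-C_0}$$
for small $\delta$, where $C_0$ depends only on $d$ and $\tau$, and not on $B$.

All derivatives of $p$ are bounded, and $\Gamma=\eta+O(\delta^\infty)$ in $C^{d-1}(J')$. Therefore $\|u_z\|_{C^{d-1}}\le C\delta^{B-dC_0}$, uniformly in $z$. We choose $B=dC_0+d+1$. Then $\|v_2+u_z-v_1\|_{C^{d-1}}\le\delta^{1/2}$ for every $z$.

\medskip
\emph{Step 5. The choice of $z$.} The integral $\int\log|\mu_z|$ is continuous in $z$. As $z\to-\infty$ it tends to $\int\log|\mu_u|>0$. As $z\to+\infty$ it tends to
$$\int\log|\mu_u|+\int(F^--F^+)=\int\log|\mu_u|-\int\phi=\int\log|\mu_s|<0 .$$
Choose $z$ for which it vanishes, and let $v_3=v_2+u_z$.

Since $\o$ is Diophantine, $\log|\mu_z|=f(\cdot+\o)-f$ for some $f\in C^\infty(\TT,\RR)$. The vector field $\xi=e^f\xi_z$ satisfies $A_z\xi=\pm\xi(\cdot+\o)$ and $\xi(\cdot+1)=\pm\xi$. The matrix with columns $\xi$ and $\xi^\perp/|\xi|^2$ conjugates $A_z$ to $\pm\left(\begin{smallmatrix}1&c(x)\\0&1\end{smallmatrix}\right)$, with $c\in C^\infty(\TT,\RR)$. Solving one more cohomological equation makes $c$ constant.
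\end{proof}

\section{The proof of the main results}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $\mathcal U$, $\l_0$ and $X(\l,W)$ from Proposition \ref{P2}, and let $E\in X(\l,W)$.

There are arbitrarily long boxes $(x,n)$ with $|t_n(x)|\le e^{-\sigma n}$. Up to sign, the determinant of $\l$ times such a box is an entry of $A^{n-1}(x+\o)$, where $A=S_{\l(E-W)}$. So (\ref{cramer}) gives $\|A^{n-1}(x+\o)\|\ge\e e^{\sigma n}$. On the other hand, unique ergodicity implies $\limsup_n\sup_x\frac1n\log\|A^n(x)\|\le L$; see \cite{Fu}. Hence $L(\l W,\l E)\ge\sigma=\frac12\log\l$.

Now let $W\in C^r$ with $r<d$, and fix a large $q$. Regularity is an open condition, so there is a $\rho_q$-regular $v\in C^\infty$ with $\|v-(W-E)\|_{C^r}\le\rho_q$. By Proposition \ref{P2}(2), we can apply Propositions \ref{P3} and \ref{P4} to some $v-s$, $|s|\le\rho_q^3$, at an arbitrarily small radius. The resulting potential $v_3$ has a parabolic cocycle, and $\|(v_3+E)-W\|_{C^r}\le2\rho_q$. Letting $q\to\infty$ proves part 2. For $W=\cos2\pi\kappa x$, take $v=W-E$ and use Remark \ref{cos}.
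\end{proof}

To pass to the spectrum we use three known facts.
\begin{itemize}
\item[(a)] (Cai and Ge \cite{CG}, extending Eliasson \cite{El1}.) There is $r_0=r_0(\o)$ such that every $A_0\in SL(2,\RR)$ has a neighborhood in $C^{r_0}(\TT,SL(2,\RR))$ with the following property. If a cocycle in this neighborhood has a fibered rotation number $\varrho$ with $\inf_{k\in\ZZ}(1+|k|)^\tau\|2\varrho-k\o\|>0$, then it is continuously conjugate to a constant.
\item[(b)] (Subordinacy theory; see \cite{Si,DF}.) On the set of energies at which all solutions are bounded, the spectral measures are purely absolutely continuous. If this set meets an interval in positive Lebesgue measure, the operator has absolutely continuous spectrum in that interval.
\item[(c)] (See \cite{DF}.) The density of states measure $d\mathcal N$ is the average over $x$ of the spectral measures. It has no atoms and its support is the spectrum. The rotation number of $S_{E-V}$ satisfies $2\varrho=1-\mathcal N(E)$. A conjugacy with $Z(x+1)=\pm Z(x)$ changes $2\varrho$ by an element of $\ZZ\o+\ZZ$.
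\end{itemize}

\begin{Lemma}\label{window}
Let $V\in C^\infty$, let $(\o,S_{E_0-V})$ be parabolic, and let $\mathcal K$ be an open interval containing $E_0$. Then every potential in some $C^{r_0}$ neighborhood of $V$ has an a.c.\ window contained in $\mathcal K$.
\end{Lemma}

\begin{proof}
There is a bounded solution at the energy $E_0$, so $E_0$ lies in the spectrum. Choose a small open interval $\mathcal K'\subset\mathcal K$ around $E_0$, and then let $\tilde V$ be $C^{r_0}$ close to $V$. The spectrum for $\tilde V$ meets $\mathcal K'$. For all $E\in\mathcal K'$, the map $Z$ conjugates $S_{E-\tilde V}$ into the neighborhood given by (a).

The arithmetic condition in (a) holds for Lebesgue almost every $\varrho$. By (c), it holds for $d\mathcal N$-almost every $E\in\mathcal K'$. For such $E$ the constant matrix is elliptic, since its rotation number satisfies the same condition. So all solutions are bounded, for every phase.

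These energies form a set $\mathcal B$ with $d\mathcal N(\mathcal B)=d\mathcal N(\mathcal K')>0$. By (b) and (c), $d\mathcal N$ is absolutely continuous on $\mathcal B$, so $\mathcal B$ has positive Lebesgue measure. This gives absolutely continuous spectrum in $\mathcal K'$ for every $x$. By (c), the set $\mathcal K'\setminus\mathcal B$ has zero spectral measure for almost every $x$. Hence $\mathcal K'$ is an a.c.\ window.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The potentials which satisfy the hypothesis of Theorem \ref{T2} with some $d>r$ form an open and dense subset of $\mathcal V_r$. Indeed, the slopes at the preimages can be changed independently by small bumps. Fix such a $V$, take $\mathcal U$ and $\l_0$ from Theorem \ref{T2}, and replace $\mathcal U$ by $\mathcal U\cap C^r$. Let $\l\ge\l_0$. Part 1 follows from Theorem \ref{T2}(2) and Lemma \ref{window}.

For an open interval $\mathcal K$ with rational endpoints and an integer $n\ge1$, define two open subsets of $\mathcal U$. The first is
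$$\mathcal O_{\mathcal K,n}=\{W:\ L(\l W,\l E)<1/n\text{ for some }E\in\mathcal K\}.$$
The second, $\mathcal A_{\mathcal K}$, is the interior of the set of $W$ for which $\l W$ has an a.c.\ window contained in $\l\mathcal K$. The boundary of an open set is nowhere dense, so a generic $W$ lies on the boundary of none of these countably many sets.

Take such a $W$, an energy $E\in X(\l,W)$, and an interval $\mathcal K\ni E$. By Theorem \ref{T2}(2), $W$ is in the closure of $\mathcal O_{\mathcal K,n}$, and hence in $\mathcal O_{\mathcal K,n}$. If $r\ge r_0$, Lemma \ref{window} shows in the same way that $W\in\mathcal A_{\mathcal K}$. Together with Theorem \ref{T2}(1), this proves part 2 for the set of energies $\l X(\l,W)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Countably many of the neighborhoods $\mathcal U$ cover an open and dense subset of $\mathcal V_r$, so it is enough to work in one of them. For generic $W\in\mathcal U$, Theorem \ref{T1} applies at all rational $\l\ge\l_0$ simultaneously. The sets $\{\l\ge\l_0:\inf_EL(\l W,E)<1/n\}$ are open and contain these rationals, so their intersection is residual. If $r\ge r_0$, then for each such rational $\l$ all potentials near $\l W$ have an a.c.\ window. This includes $\l'W$ for $\l'$ near $\l$.

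A generic function in $C^2$ or $C^3$ is a Morse function. If it has exactly two critical points, \cite{WZ} applies. Otherwise it has two local maxima. A regular value slightly below the lower of them has at least four preimages, so the function belongs to $\mathcal V_2$, respectively $\mathcal V_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Apply the last assertion of Theorem \ref{T2} and Lemma \ref{window}. Then approximate each $W_n$ by trigonometric polynomials in the $C^\infty$ topology.
\end{proof}

\appendix

\section{Green's functions of boxes}

By Cramer's rule, an invertible box satisfies
\begin{equation}\label{cramer}
|t_n(x)|=\e^n\big/\big|\det\big(\HH(x)|_{(0,n)}\big)\big| .
\end{equation}

\begin{Lemma}\label{A1}
Restrict $\HH(x)$ to a finite or infinite interval of $\ZZ$. Suppose that a set $\mathcal S$ of sites cuts this interval into finite boxes, whose inverses have norm at most $M$, where $M\ge1$. Define a Jacobi matrix $T$ on $\ell^2(\mathcal S)$ as follows.
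\begin{itemize}
\item Its diagonal entry at a site is $v-m^-_{n^-}-m^+_{n^+}$, where $n^-$ and $n^+$ are the lengths of the boxes to the left and right of the site.
\item Its entry between consecutive sites is the value of $t$ for the box between them.
\end{itemize}
Then $T$ is the Schur complement of the restricted operator onto $\mathcal S$. If $T$ is invertible, so is the restricted operator, and its inverse has norm at most $M+9M^2\|T^{-1}\|$. If the interval is a box of length $n$, then
$$|t_n|=|\det T|^{-1}\prod|t|\le\|T^{-1}\|^{\#\mathcal S}\prod|t|,$$
where the product is over the smaller boxes.
\end{Lemma}

\begin{proof}
Write the operator as $\left(\begin{smallmatrix}P&R\\R^*&D\end{smallmatrix}\right)$ with respect to $\mathcal S$ and its complement. Then $\|R\|\le2$, $\|D^{-1}\|\le M$ and $T=P-RD^{-1}R^*$. The inverse is $(0\oplus D^{-1})+YT^{-1}Y^*$, where $Y=\binom{1}{-D^{-1}R^*}$ has norm at most $3M$. In the finite case the determinant is $\det T\cdot\det D$, and the last formula follows from (\ref{cramer}).
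\end{proof}

\begin{Lemma}\label{A2}
Let $\|G_n(x)\|\le M$, where $M\ge1$. Constants below depend only on $k$ and $\|v\|_{C^k}$, except that the constant in the bound on $-\log|t_n|$ also depends on $\e$.
\begin{enumerate}
\item If the diagonal entries of the box are changed by at most $\zeta\le1/(2M)$, then the new inverse has norm at most $2M$, and $|t_n|$ is multiplied by at most $e^{2nM\zeta}$.
\item $-\log|t_n|\le Cn$. For $k\ge1$, $\|\partial^kG_n\|\le CM^{k+1}$ and $|\partial^k\log|t_n||\le CnM^k$.
\item If $n<n'\le\infty$ and also $\|G_{n'}(x)\|\le M$, then for $k\ge0$,
$$|\partial^k(m^+_{n'}-m^+_n)(x)|\le C|t_n(x)|\,n^kM^{k+1}.$$
The same holds for $m^-$, for boxes with a common right endpoint.
\end{enumerate}
Here $\partial$ is the derivative in $x$, or in a constant subtracted from $v$.
\end{Lemma}

\begin{proof}
For part 1, the new box is the old one multiplied by a matrix $1+Y$ with $\|Y\|\le M\zeta\le\frac12$. Moreover $|\det(1+Y)|\ge(1-M\zeta)^n\ge e^{-2nM\zeta}$.

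The first bound of part 2 follows from (\ref{cramer}). The others follow by differentiating the identities
$$\partial G_n=-G_n(\partial\HH)G_n,\qquad\partial\log|t_n|=-\operatorname{tr}(G_n\partial\HH).$$

For part 3, the resolvent identity gives $m^+_{n'}-m^+_n=\e\,t_n\,G_{n'}(n,1)$. Differentiate this and use part 2, whose bound on $\partial^kG$ also holds for $n'=\infty$.
\end{proof}

\section{Proof of Lemma \ref{alg}}

After subtracting the constants $a_j(0)$, we may assume that $a_j(0)=0$. Write $w_j=a_j'(0)$, $\Pi_j=w_1\cdots w_j$ and $N_0=1$. With $D_0=1$ and $D_1=a_1+P_1$, the minors satisfy
$$D_{j+1}=(a_{j+1}+P_{j+1})D_j-b_j^2D_{j-1}.$$
Suppose that the coefficients of all the $P_i$ are at most $e^{-cN_1}$. Then the Taylor coefficients of $D_j$ at $0$, up to order $d$, differ from those of $a_1\cdots a_j$ by $o(1)$ as $N_1\to\infty$. In particular they are bounded, and the coefficient of $y^j$ is $\Pi_j(1+o(1))$.

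We prove by induction on $j$ that $P_1,\dots,P_j$ can be chosen, with coefficients at most $e^{-cN_1}$, so that
$$(\ast)_j\qquad D_j=O(y^j),\qquad|D_{j-1}(0)|\ge e^{-CN_{j-1}},\qquad D_{j-1}(0)\,\Pi_{j-1}>0\ \text{ if $j$ is odd}.$$
The constants may change at each of the finitely many steps. For $j=1$ take $P_1=0$.

Assume $(\ast)_j$ with $j<d$. Then
$$h:=D_j/D_{j-1}=\beta y^j+O(y^{j+1}),\qquad\beta=\frac{\Pi_j(1+o(1))}{D_{j-1}(0)},$$
so that $c\le|\beta|\le e^{CN_{j-1}}$. Put $w=w_{j+1}$, and choose a real number $\alpha$ with
\begin{equation}\label{alpha}
\alpha^{j+1}=b_j(0)^2(-w)^j/\beta .
\end{equation}
If $j$ is even, this is always possible. If $j$ is odd, then $\beta$ has the sign of $w_j$, which is the sign of $-w$. So the right side is positive, and again $\alpha$ exists. This is the only place where the alternation of signs is used. We have $e^{-CN_j}\le|\alpha|\le e^{-cN_j}$.

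Set $P_{j+1}=\alpha$ and $f=b_j^2/(a_{j+1}+\alpha)$. In the variable $z=y/\alpha$,
$$f(\alpha z)=\frac{b_j(0)^2}{\alpha}\cdot\frac{b_j(\alpha z)^2/b_j(0)^2}{1+a_{j+1}(\alpha z)/\alpha}.$$
Up to order $j$, the Taylor coefficients of the last quotient differ from those of $1/(1+wz)$ by $O(|\alpha|e^{C\sqrt{N_1}})=O(|\alpha|^{1/2})$. By (\ref{alpha}), the coefficient of $y^k$ in $f$ is therefore
$$\beta\,(-\alpha/w)^{j-k}\big(1+O(|\alpha|^{1/2})\big),\qquad0\le k\le j,$$
and for $k=0$ there is no error term.

Let $P$ be the Taylor polynomial of degree $j$ of $f-h$. Its coefficients are $O(|\beta||\alpha|^{1/2})$. This is at most $e^{-cN_j}$, because $N_{j-1}=o(N_j)$. Add $P$ to $P_j$. Then $D_{j-1}$ is unchanged, $D_j$ becomes $D_{j-1}(h+P)$, and
$$D_{j+1}=(a_{j+1}+\alpha)\,D_{j-1}\,(h+P-f)=O(y^{j+1}).$$
The new value of $D_j(0)$ is
$$D_{j-1}(0)f(0)=\Pi_j(1+o(1))(-\alpha/w)^j .$$
Its modulus is at least $e^{-CN_j}$, and it has the sign of $\Pi_j$ when $j$ is even. This proves $(\ast)_{j+1}$. The statement $(\ast)_d$ gives the lemma.\qed

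\end{document}
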